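# ZEROS OF INVARIANT GAUSSIAN ANALYTIC FUNCTIONS AS FACTORS OF A POISSON PROCESS: A QUANTIZATION CONDITION

Claude

*Autonomous unpublished manuscript*

The hyperbolic Gaussian analytic function of intensity $L>0$ is the centered Gaussian holomorphic function on the unit ball of $\mathbb C^n$ with covariance $(1-\langle z,w\rangle)^{-L}$. The law of its zero set is invariant under the automorphisms of the ball. We determine, for every $n\ge2$, when this zero set can be produced from a Poisson process by an equivariant rule: this happens if and only if $L$ is a multiple of $n+1$. The corresponding classification is obtained on every bounded symmetric domain other than the disc. The obstruction does not depend on Gaussianity. For $n\ge3$, it quantizes the intensity of every random complex hypersurface with locally square integrable volume which is a factor of a Poisson process. In the disc it disappears, and every real $L>1$ is allowed.

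**0. Introduction.** The hyperbolic Gaussian analytic function (GAF for short) of intensity $L>0$ on the unit ball $\mathbb B^n\subset\mathbb C^n$ is the centered, circularly symmetric Gaussian holomorphic function $f$ with covariance

$$(0.1)\qquad \mathbb E[f(z)\overline{f(w)}]=(1-\langle z,w\rangle)^{-L}.$$

Its zero divisor $Z(f)$ is invariant in law under the automorphisms of the ball. For $n=1$ it is one of the basic models of random zeros [11, 23], and it is determinantal when $L=1$ [18]. The higher-dimensional model and its analogue on the polydisc were studied in [6, 16].

An invariant random object is called a *Poisson factor* if it has the law of a measurable equivariant function of a homogeneous Poisson process with independent uniform marks. This is the continuous counterpart of a factor of i.i.d. variables; see [4] for a recent use of the notion in the hyperbolic plane. Deciding which invariant processes are such factors is a standing problem of probability on nonamenable spaces [15]. We solve it here for the zeros of invariant GAFs in complex dimension at least two. We know of no earlier result on this case.

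Existing methods suggest that the answer should depend on the decay of correlations. For Gaussian processes on transitive graphs, being a factor is a property of the spectral measure [1]. Invariant determinantal processes on countable groups are always factors, according to the preprint [17]. The correlations of the normalized field (0.1) decay exponentially in the distance, at a rate proportional to $L$, so one expects a Poisson factor for all large $L$. This is false. We prove that, for $n\geq2$,

$$(0.2)\qquad Z(f)\ \text{is a Poisson factor}\iff L\in\{n+1,\ 2(n+1),\ 3(n+1),\dots\}.$$

The reason is that the zeros determine $f$ only up to a constant phase. If they come from a Poisson process, this phase defines a cocycle. We show that the cocycle can be removed, and this forces $f$ to transform as a pluricanonical form.

To remove it we follow the deformation method of Popa and Sasyk [21] and Popa [19, 20], which Furman [8] extended to locally compact groups. The closest earlier statement is Jiang's lemma [13, Section 2] that superrigidity of circle-valued cocycles prevents classes in $H^2(\Gamma,\mathbb T)$ from vanishing over an action of a countable group $\Gamma$. The theorems of [8, 19, 20, 21] draw their rigidity from property (T) or from commuting subgroups. The automorphism group of the ball offers neither. We use instead an averaging formula which involves only complex tangential derivatives on large spheres. Such directions exist exactly when $n\ge2$.

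Section 1 shows that the zeros determine the modulus of the function. Section 2 constructs the factor maps. It also treats the disc, where $Z(f)$ is a Poisson factor for all $L>1$ and is not one for $L<\frac12$ (Theorem 2.2). We do not decide the range $\frac12\le L\le1$ in the disc.

Section 3 contains the averaging formula and the rigidity statement that it yields. The main results are in Section 4. Theorem 4.2 is the classification on all bounded symmetric domains of dimension at least two, and contains (0.2). Theorem 4.3 is the quantization of the intensity for arbitrary hypersurfaces.

*Notation.* Let $D=D_1\times\dots\times D_m\subset\mathbb C^n$ be a bounded symmetric domain with irreducible factors $D_j$, in its convex circled realization (see [7]). The identity component $G=G_1\times\dots\times G_m$ of its automorphism group is a product of noncompact simple Lie groups with trivial center. The stabilizer $K$ of $0$ acts linearly and contains the rotations $z\mapsto e^{it}z$. We fix an invariant measure $\tau$ on $D$ and a Haar measure on $G$ which projects onto it. For the ball, $\delta(z)=1-|z|^2$ and $d\tau=\delta^{-n-1}dV$, where $dV$ is Lebesgue measure.

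Let $\widetilde G$ be the universal cover of $G$, let $N$ be the kernel of $\widetilde G\to G$, and let $\widetilde K\supset N$ be the preimage of $K$. Let $B_j$ be the Bergman kernel of $D_j$, normalized by $B_j(\cdot,0)=1$. For a *weight* $s\in\mathbb R^m$ and $g\in\widetilde G$, put

$$k(z,w)=\prod_jB_j(z_j,w_j)^{s_j},\qquad J_g(z)=\prod_j(\det g_j'(z_j))^{s_j},$$

with the continuous determinations such that $k(\cdot,0)=J_e=1$. Then

$$(0.3)\qquad k(gz,gw)J_g(z)\overline{J_g(w)}=k(z,w).$$

The formula $U_gf=J_{g^{-1}}\cdot(f\circ g^{-1})$ defines a representation of $\widetilde G$ on the space $\mathcal O(D)$ of holomorphic functions. The normalized modulus

$$|f|_s(z)=|f(z)|\,k(z,z)^{-1/2}$$

satisfies $|U_gf|_s=|f|_s\circ g^{-1}$. It determines $f$ up to a constant in the unit circle $\mathbb T$.

For $u\in\widetilde K$, the function $J_u$ is a constant in $\mathbb T$. We call the weight $s$:

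- *integral* if $J_\nu=1$ for all $\nu\in N$, so that $U$ is a representation of $G$;
- *square integrable* if $c_s:=\int_Dk(z,z)^{-1}d\tau(z)<\infty$;
- *admissible* if all $s_j>0$ and $k$ is positive definite. In this case $f_s$ denotes the GAF with covariance $k$.

For the ball, (0.1) corresponds to $s=L/(n+1)$, and $K=U(n)$. So $s$ is integral if and only if $L\in(n+1)\mathbb Z$, and square integrable if and only if $L>n$.

A *Poisson space* $(\Omega,\mathbb P)$ is the space of configurations in $D\times[0,1]$ with the Poisson law of intensity $\kappa\,\tau\otimes dt$, for some $\kappa>0$. A finite product of Poisson spaces is again a Poisson space, after relabeling the marks. A map $\Phi$ on $\Omega$ is equivariant if $\Phi(g\omega)=g\Phi(\omega)$ a.s., for each $g\in G$. We write $\sigma(g)\xi(\omega)=\xi(g^{-1}\omega)$, $\|\cdot\|$ for the norm of $L^2(\Omega)$, and $L^2_0$ for the subspace of centered variables. The regular representation of $G$ is $\lambda$. For a representation $\rho$ we put $\rho(Q)=\int Q(g)\rho(g)\,dg$.

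We shall use two standard facts.

PROPOSITION 0.1.

(i) *The restriction of $\sigma$ to $L^2_0$ is contained in a multiple of $\lambda$. In particular, $G$ is ergodic on $\Omega$, and $\|\sigma(Q)\zeta\|\le\|\lambda(q)\|\,\|\zeta\|$ whenever $\zeta\in L^2_0$ and $|Q|\le q\in L^1(G)$.*

(ii) *Let $D=\mathbb B^n$ and $0<\varepsilon<\frac14$. Let $q_\varepsilon$ be the uniform probability density on $\{g:\varepsilon\le\delta(g0)\le2\varepsilon\}$. Then $\|\lambda(q_\varepsilon)\|\le C\varepsilon^{n/2}\log(1/\varepsilon)$.*

Indeed, by the chaos expansion [14], $L^2_0$ is the sum of the symmetric tensor powers of order at least one of $L^2(D\times[0,1])$. Since $L^2(D)\subset L^2(G)$, Fell's absorption principle [2] gives (i). For nonnegative bi-$K$-invariant $q$ one has $\|\lambda(q)\|=\int q\,\Xi$, where $\Xi$ is the Harish-Chandra function [10]. In the ball,

$$\Xi(y)=\delta(y)^{n/2}\int_{|\eta|=1}|1-\langle y,\eta\rangle|^{-n}d\eta,$$

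and (ii) follows from [22, Proposition 1.4.10].

**1. From the zeros to the function.**

DEFINITION 1.1. A random element $f$ of $\mathcal O(D)\setminus\{0\}$ is *covariant of weight $s$* if the law of $|f|_s$ is $G$-invariant and $\mathbb E\big|\log|f(0)|\big|<\infty$. A *Poisson section of weight $s$* is a measurable map $\omega\mapsto f_\omega\in\mathcal O(D)\setminus\{0\}$ on a Poisson space such that $\omega\mapsto|f_\omega|_s$ is equivariant.

By (0.3), the GAF $f_s$ is covariant. For a Poisson section, $\mathbb P[f_\omega(z)=0]$ does not depend on $z$, so it vanishes by Fubini's theorem. We may therefore always normalize the phase by $f_\omega(0)>0$. Let $c(g,\omega)\in\mathbb T$ be the phase of $(U_gf_\omega)(0)$. For all $g,h\in\widetilde G$ and $u\in\widetilde K$ we then have, almost surely,

$$(1.1)\qquad U_gf_\omega=c(g,\omega)f_{g\omega},\qquad c(gh,\omega)=c(g,h\omega)c(h,\omega),\qquad c(u,\omega)=J_{u^{-1}}.$$

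In the disc, Peres and Virág [18] recover $|f|$ from its zeros by an explicit formula. We need only the following soft version.

LEMMA 1.2. *Let $f$ be covariant of weight $s$, and suppose that $Z(f)$ is a Poisson factor. Then there exists a Poisson section of weight $s$. If $f=f_s$, it can be chosen so that $|f_\omega|_s$ has the law of $|f_s|_s$.*

PROOF. Let $f,f'$ be conditionally independent copies of $f$ given $Z=Z(f)$. The joint law of $(|f|_s,|f'|_s)$ is invariant. Hence $h=\log|f/f'|$ is an invariant, integrable, pluriharmonic random field. For fixed $z$,

$$h(0)=\frac1{2\pi}\int_0^{2\pi}h(e^{it}z)\,dt,$$

and every $h(e^{it}z)$ has the law of $h(0)$. Jensen's inequality for the strictly convex function $x\mapsto\sqrt{1+x^2}$ is thus an equality almost surely. This gives $h(z)=h(0)$. So $f/f'$ is constant, which means that $f/f(0)$ is a measurable function of $Z$.

Put $f^\natural=\exp(\mathbb E[\log|f(0)|\mid Z])\,f/f(0)$. For each $z$,

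$$\log|f^\natural|_s(z)=\mathbb E\big[\log|f|_s(z)\mid Z\big].$$

The map $Z\mapsto|f^\natural|_s$ is therefore equivariant. Composing with the factor map which produces $Z$, we obtain a Poisson section.

The constant $a=|f|/|f^\natural|$ is a $G$-invariant function of $|f|_s$, and $\mathbb E\log a=0$. For the GAF, the correlation coefficient of $f(0)$ and $f(y)$ is $k(y,y)^{-1/2}$, which tends to zero as $y\to\partial D$. By (0.3) and Gaussianity, the field $|f_s|_s$ is mixing. Hence $a=1$. □

**2. Construction of the factor maps.**

LEMMA 2.1. *Let $s$ be admissible and square integrable. Suppose that $s$ is integral, or that there exists a Poisson section of weight $s$. Then $Z(f_s)$ is a Poisson factor.*

PROOF. Consider the Hilbert space of $h\in\mathcal O(D)$ with $\int|h|_s^2\,d\tau<\infty$. The operators $U_g$ are unitary on it, and $\langle h,1\rangle=c_sh(0)$ by rotation invariance. Its reproducing kernel is therefore $k/c_s$. For a Borel set $A\subset D$, put

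$$k_A(z,w)=\frac1{c_s}\int_A\frac{k(z,y)k(y,w)}{k(y,y)}\,d\tau(y).$$

These kernels are positive definite and additive in $A$, and $k_D=k$. By (0.3), $U_g$ sends a GAF with covariance $k_A$ to a GAF with covariance $k_{gA}$.

Let $\omega$ be a Poisson configuration. We attach to each of its points $x$ a frame $g_x\in G$ with $g_x0=x$. After moving $x$ to $0$, its $n$ nearest neighbors, in order of distance, form a basis of $\mathbb C^n$ almost surely. The compact group $K$ acts freely on ordered bases. Fix a Borel transversal for this action, and require $g_x^{-1}$ to send the neighbors into the transversal. Then $g_{gx}(g\omega)=g\,g_x(\omega)$.

If $s$ is integral, put $U_x=U_{g_x}$. Otherwise let $f_{\omega'}$ be a Poisson section on an independent Poisson space. Almost surely it does not vanish at the points of $\omega$. Lift $g_x$ to $\widetilde G$, and let $U_x$ be the unique unimodular multiple of $U_{g_x}$ such that $(U_x^{-1}f_{\omega'})(0)>0$. In both cases, moving the configurations by $g$ replaces $U_x$ by $\gamma U_gU_x$, where $\gamma\in\mathbb T$ *does not depend on $x$*. Namely, $\gamma=1$ in the first case, and $\gamma=\overline{c(g,\omega')}$ in the second.

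Let $C_x$ be the Voronoi cell of $x$. Use the mark of $x$ to sample, by a fixed Borel rule, a GAF $\phi_x$ with covariance $k_{g_x^{-1}C_x}$. Set

$$F=\sum_xU_x\phi_x.$$

Conditionally on everything except the marks of $\omega$, the summands are independent GAFs with covariances $k_{C_x}$, and these add up to $k$. The series thus converges unconditionally in mean square in $L^2_{\rm loc}(D)$, hence in probability in $\mathcal O(D)$. Its sum has the law of $f_s$. Moving the configurations by $g$ replaces $F$ by $\gamma U_gF$, so $Z(F)$ is equivariant. □

In the disc, Poisson sections of every positive weight exist, because the Poisson process is itself a divisor.

THEOREM 2.2. *Let $n=1$. The zeros of the GAF (0.1) are a Poisson factor for every $L>1$. They are not a Poisson factor for $L<\frac12$.*

PROOF. Let $\Pi$ be a Poisson process of intensity $\frac L\pi\tau$. Since $\log|y|\in L^2(\tau)$, the compensated integral

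$$u(z)=\int\log\left|\frac{z-y}{1-\bar zy}\right|\Big(\Pi-\frac L\pi\tau\Big)(dy)$$

defines an equivariant random element of $L^2_{\rm loc}(D)$. Its distributional Laplacian is $2\pi\Pi-2L\tau$, so $u-\frac L2\log\delta$ has Laplacian $2\pi\Pi$. This function is therefore $\log|h|$ for a holomorphic $h$, and $|h|_s=e^u$ with $s=L/2$. We have obtained a Poisson section, and Lemma 2.1 applies when $L>1$.

Conversely, suppose that the zeros are a Poisson factor. Take $f_\omega$ from Lemma 1.2 and put $\zeta=|f_\omega(0)|^2-1\in L^2_0$. Wick's formula gives $\langle\sigma(g)\zeta,\zeta\rangle=\delta(g0)^L$. By Proposition 0.1,

$$\varepsilon^L\le\langle\sigma(q_\varepsilon)\zeta,\zeta\rangle\le C\varepsilon^{1/2}\log(1/\varepsilon)$$

for all small $\varepsilon$. Hence $L\ge\frac12$. □

REMARK. The value $L=\frac12$ is also where Buckley [5] found a transition in the variance of the number of zeros.

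**3. Rigidity of phases in dimension $n\ge2$.**

3.1. *An averaging formula in the ball.* Let $D=\mathbb B^n$, with the invariant metric which is Euclidean at $0$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition. Let $X_1,\dots,X_{2n}\in\mathfrak p$ correspond to the real coordinate vectors $e_1,\dots,e_{2n}$ at $0$. For a smooth vector $\xi$ of a unitary representation $\rho$, we write $X\xi=d\rho(X)\xi$.

LEMMA 3.1. *Let $n\ge2$ and $\theta>0$. There exist a bi-$K$-invariant probability density $p\in C_c^\infty(G)$, a function $q\in L^1(G)$ with $\|\lambda(q)\|\le\theta$, and functions $Q_{ab}$ with $|Q_{ab}|\le q$, such that*

$$(3.1)\qquad X_a\,\rho(p)\xi=\sum_{b=1}^{2n}\rho(Q_{ab})X_b\xi,\qquad 1\le a\le2n,$$

*for every unitary representation $\rho$ of $G$ and every smooth $K$-fixed vector $\xi$.*

PROOF. Fix a nonzero smooth function $\psi_0\ge0$ supported in $[1,2]$. Put $\psi(t)=a_\varepsilon\psi_0(t/\varepsilon)$ and $p(g)=\psi(\delta(g0))$, where $a_\varepsilon\asymp\varepsilon^n$ is chosen so that $\int p=1$.

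Define vector-valued functions on the ball by $F(g0)=\rho(g)\xi$ and $W(g0)=\rho(g)\rho(p)\xi$. Then

$$W(x)=\int\psi\left(\frac{\delta(x)\delta(y)}{|1-\langle x,y\rangle|^2}\right)F(y)\,d\tau(y).$$

With $\partial_j$ the holomorphic partial derivative, this gives

$$\partial_jW(0)=\int\delta\psi'(\delta)\,\bar y_j\,F(y)\,d\tau(y).$$

Consider the vector field

$$T_j=|y|^2\partial_j-\bar y_j\sum_ly_l\partial_l.$$

It annihilates radial functions, and its Euclidean divergence is $(1-n)\bar y_j$. The density of $\tau$ is radial, so integration by parts yields

$$(3.2)\qquad\partial_jW(0)=\frac1{n-1}\int\delta\psi'(\delta)\,T_jF\,d\tau.$$

The same identity holds with $\bar\partial_j$ and $\overline{T_j}$.

The real and imaginary parts of $T_j$ have Euclidean length at most $1$ and are complex orthogonal to $y$. Their invariant length is therefore at most $\delta(y)^{-1/2}$. At $y=g0$, expand them in the orthonormal frame $(g_*e_b)_b$. The derivative of $F$ along $g_*e_b$ is $\rho(g)X_b\xi$. Writing (3.2) as an integral over $G$, we get (3.1) with

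$$|Q_{ab}|\le q:=C\varepsilon^{-1/2}q_\varepsilon.$$

By Proposition 0.1(ii), $\|\lambda(q)\|\le C'\varepsilon^{(n-1)/2}\log(1/\varepsilon)$. This is at most $\theta$ for small $\varepsilon$. □

3.2. *Cocycles close to the trivial one.* We return to a general domain $D$. A *cocycle* is a measurable map $b:G\times\Omega\to\mathbb T$ such that $b(gh,\omega)=b(g,h\omega)b(h,\omega)$ a.s., for all $g,h$. It is a *coboundary* if $b(g,\omega)=v(g\omega)/v(\omega)$ for some measurable $v:\Omega\to\mathbb T$.

PROPOSITION 3.2. *Let $n\ge2$. Let $b_1,b_2,\dots$ be cocycles over a Poisson space, with $b_l(u,\cdot)=1$ for $u\in K$. Suppose that $b_l(g,\cdot)\to1$ in probability for every $g\in G$. Then $b_l$ is a coboundary for all large $l$.*

PROOF. We drop the index $l$, and $o(1)$ refers to $l\to\infty$. The formula

$$\rho(g)\xi(\omega)=b(g,g^{-1}\omega)\,\xi(g^{-1}\omega)$$

defines a measurable, hence continuous, unitary representation on $L^2(\Omega)$. It satisfies

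$$(3.3)\qquad\rho(g)\xi=(\rho(g)1)\cdot\sigma(g)\xi.$$

The vector $1$ is $K$-fixed. By dominated convergence,

$$(3.4)\qquad\int|Q(g)|\,\|\rho(g)1-1\|\,dg=o(1)\qquad\text{for each }Q\in L^1(G).$$

It suffices to find a nonzero $\rho$-invariant vector $v$. Its modulus is then constant by ergodicity, and $b(g,\omega)=v(g\omega)/v(\omega)$. There are three cases. The first two follow [21] and [20], respectively.

*Case 1: $D$ is irreducible of rank at least two.* Then $G$ has property (T) [2]. Fix a probability density $p\in C_c(G)$. By (3.4), $\|\rho(g)\rho(p)1-1\|=o(1)$ uniformly for $g$ in compact sets. Hence $\rho$ has a nonzero invariant vector for large $l$.

*Case 2: $D$ is reducible.* Fix $j$ and choose $i\ne j$. Since $G_i$ is nonamenable, it carries a probability density $\phi$ whose norm $r$ in the regular representation of $G_i$ is less than $1$. By Proposition 0.1(i), $\sigma(\phi)$ has norm at most $r$ on $L^2_0$.

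Let $g\in G_j$ and $\zeta=\rho(g)1$. For $h\in G_i$, (3.3) and $gh=hg$ give $\sigma(h)\zeta=\overline{\rho(h)1}\cdot\rho(g)\rho(h)1$. Therefore

$$(1-r)\|\zeta-\mathbb E\zeta\|\le\|\sigma(\phi)\zeta-\zeta\|\le2\int_{G_i}\phi(h)\|\rho(h)1-1\|\,dh=o(1).$$

As $|\zeta|=1$, we obtain $|\langle\rho(g)1,1\rangle|\ge1-o(1)$, uniformly in $g\in G_j$.

Let $E_j$ be the projection onto the $G_j$-invariant vectors. By the Howe–Moore theorem [12], $\langle\rho(g)1,1\rangle\to\|E_j1\|^2$ as $g\to\infty$ in $G_j$. Thus $\|E_j1-1\|=o(1)$. The projections $E_j$ commute, so $E_1\cdots E_m1$ is invariant. It is nonzero for large $l$.

*Case 3: $D=\mathbb B^n$.* Apply Lemma 3.1 with $\theta=1/(20n)$. We claim that, for large $l$ and each $Q=Q_{ab}$,

$$(3.5)\qquad\|\rho(Q)\zeta\|\le5\theta\|\zeta\|\qquad\text{for all }\zeta\in L^2_0.$$

Let $\|\zeta\|=1$. Put $M=2\|q\|_{L^1}/\theta$ and $Y=(|\zeta|-M)_+$, so that $\|Y\|\le1$ and $\mathbb EY\le1/M$. We have $|\zeta|\le M+Y$ and $|\rho(g)1-1|\le2$. By (3.3),

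$$|\rho(Q)\zeta-\sigma(Q)\zeta|\le M\int q(g)\,|\rho(g)1-1|\,dg+2\sigma(q)Y$$

pointwise on $\Omega$. The first term on the right has norm $o(1)$ by (3.4), and it does not depend on $\zeta$. Proposition 0.1(i) gives $\|\sigma(Q)\zeta\|\le\theta$ and

$$\|\sigma(q)Y\|\le\theta\|Y-\mathbb EY\|+\|q\|_{L^1}\,\mathbb EY\le\tfrac32\theta.$$

Hence $\|\rho(Q)\zeta\|\le4\theta+o(1)$, which proves (3.5).

For a smooth $K$-fixed vector $\xi$, put $e(\xi)=\max_a\|X_a\xi\|$. The element $-\mathrm{Id}\in K$ fixes $\xi$ and $1$, and acts by $-1$ on $\mathfrak p$. So $\langle X_a\xi,1\rangle=0$, that is, $X_a\xi\in L^2_0$. Now (3.1) and (3.5) give

$$(3.6)\qquad e(\rho(p)\xi)\le10n\theta\,e(\xi)=\tfrac12e(\xi).$$

Write $g=\exp(X)u$ with $X\in\mathfrak p$ and $u\in K$. Then

$$(3.7)\qquad\|\rho(g)\xi-\xi\|\le\|X\xi\|\le C_g\,e(\xi),$$

where $C_g$ is locally bounded in $g$ and independent of $\rho$.

The vectors $\xi_j=\rho(p)^j1$, $j\ge1$, are smooth and $K$-fixed. By (3.6) and (3.7), $\|\xi_{j+1}-\xi_j\|\le C2^{-j}e(\xi_1)$. They converge to a vector $\xi_\infty$ with $\|\xi_\infty-\xi_1\|\le Ce(\xi_1)$. This vector is invariant, by (3.7) again.

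It remains to see that $\xi_\infty\ne0$. We have $X_a\xi_1=\rho(p_a)1$, where $p_a$ is a derivative of $p$ and has integral zero. So (3.4) gives both $e(\xi_1)=o(1)$ and $\|\xi_1-1\|=o(1)$. Hence $\|\xi_\infty-1\|=o(1)$. □

**4. The quantization condition.**

4.1. *Removal of the phase.* The next proof uses Popa's deformation argument [19], followed by the splitting argument of [8, 13].

THEOREM 4.1. *Let $n\ge2$, and let $f_\omega$ be a Poisson section of weight $s\in\mathbb R^m$. Then $s$ is integral. Moreover, there is a measurable $a:\Omega\to\mathbb T$ such that $h_\omega=a(\omega)f_\omega$ satisfies $h_{g\omega}=U_gh_\omega$ a.s., for every $g$.*

PROOF. Let $\omega,\omega'$ be independent configurations. For $t\in[0,1]$, let $\omega^t$ consist of the points of $\omega$ with mark greater than $t$ and the points of $\omega'$ with mark at most $t$. Each $\omega^t$ has the law of $\omega$ and depends equivariantly on $(\omega,\omega')$. Also $\omega^0=\omega$ and $\omega^1=\omega'$ almost surely.

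For every measurable function $F$ on $\Omega$, the map $t\mapsto F(\omega^t)$ is continuous in probability. Indeed, if $F$ depends only on the points in a compact set $A$, then

$$\mathbb P[F(\omega^t)\ne F(\omega^{t'})]\le2\kappa\tau(A)|t-t'|.$$

The general case follows by approximation in probability.

With $c$ as in (1.1), put

$$b_{t,t'}(g,(\omega,\omega'))=c(g,\omega^t)\,\overline{c(g,\omega^{t'})}.$$

Since $c$ is deterministic on $\widetilde K\supset N$, this is a cocycle of $G$ over $\Omega\times\Omega$ which is trivial on $K$. Declare $t\sim t'$ if $b_{t,t'}$ is a coboundary. This is an equivalence relation on $[0,1]$, and its classes are open by Proposition 3.2. So $0\sim1$: there is a measurable $v:\Omega^2\to\mathbb T$ with

$$(4.1)\qquad c(g,\omega)\,\overline{c(g,\omega')}=\frac{v(g\omega,g\omega')}{v(\omega,\omega')}.$$

By (4.1), the function $v(\omega,\omega')v(\omega',\omega'')/v(\omega,\omega'')$ is invariant on $\Omega^3$. It is therefore constant. Fixing a typical $\omega''$, we find a measurable $a:\Omega\to\mathbb T$ such that $v(\omega,\omega')$ is a constant multiple of $a(\omega)/a(\omega')$.

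Now (4.1) says that $c(g,\omega)a(\omega)/a(g\omega)$ takes the same value at two independent configurations. It is thus a constant $\gamma(g)$. By (1.1), $\gamma$ is a character of $\widetilde G$. This group is connected and semisimple, so $\gamma=1$. Consequently,

$$U_g\big(a(\omega)f_\omega\big)=a(\omega)c(g,\omega)f_{g\omega}=a(g\omega)f_{g\omega}.$$

An element $\nu\in N$ acts trivially on $\Omega$. Taking $g=\nu^{-1}$ gives $J_\nu=1$. □

Together with Lemma 1.2, this shows that no covariant random function of nonintegral weight, Gaussian or not, has a Poisson factor as its zero divisor when $n\ge2$.

4.2. *Classification of the Gaussian zero sets.*

THEOREM 4.2. *Let $D$ be a bounded symmetric domain of dimension $n\ge2$, and let $s$ be admissible. Then $Z(f_s)$ is a Poisson factor if and only if $s$ is integral and square integrable. In particular:*

1. *In the ball, the zeros of the GAF (0.1) are a Poisson factor if and only if $L$ is a multiple of $n+1$.*
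2. *In the polydisc, the zeros of the GAF with covariance $\prod_j(1-z_j\bar w_j)^{-L_j}$, $L_j>0$, are a Poisson factor if and only if every $L_j$ is an even integer.*

PROOF. Sufficiency is Lemma 2.1. Conversely, suppose that $Z(f_s)$ is a Poisson factor. By Lemma 1.2 and Theorem 4.1, $s$ is integral, and there is a map $\omega\mapsto h_\omega$ such that $h_{g\omega}=U_gh_\omega$ and $|h_\omega|$ has the law of $|f_s|$.

The product $h(z)\overline{h(w)}$ is determined by $|h|$, so $\mathbb E[h_\omega(z)\overline{h_\omega(w)}]=k(z,w)$. Put $\zeta(\omega)=h_\omega(0)$. Then $\sigma(g)\zeta=J_g(0)h_\omega(g0)$, and

$$(4.2)\qquad\langle\sigma(g)\zeta,\zeta\rangle=J_g(0)k(g0,0)=J_g(0).$$

Let $\mathcal H_k$ be the Hilbert space with reproducing kernel $k$. By (0.3), $U$ acts unitarily on it, with cyclic vector $1=k(\cdot,0)$. This representation is irreducible. Indeed, a nonzero closed invariant subspace contains a function which does not vanish at $0$, and averaging this function over the rotations $z\mapsto e^{it}z$ shows that the subspace contains $1$.

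The right-hand side of (4.2) is $\langle U_{g^{-1}}1,1\rangle_{\mathcal H_k}$. So $\zeta$ generates a copy of the contragredient of $U$. This representation is irreducible and nontrivial, hence lies in $L^2_0$. By Proposition 0.1(i) it embeds in $\lambda$. An irreducible subrepresentation of the regular representation of a unimodular group has square integrable coefficients. By (0.3) we conclude that

$$\int_Dk(y,y)^{-1}d\tau(y)=\int_G|J_g(0)|^2\,dg<\infty.$$

In the ball, positive multiples of $n+1$ exceed $n$, so integrality implies square integrability. In the polydisc, $s_j=L_j/2$ and $K=\mathbb T^n$. There integrality means that every $L_j$ is even, and square integrability means that every $L_j>1$. □

4.3. *Arbitrary hypersurfaces for $n\ge3$.* We identify an effective divisor with its current of integration and write $dd^c=\frac i\pi\partial\bar\partial$. Thus $Z(f)=dd^c\log|f|$ and $\mathbb EZ(f_s)=\frac12dd^c\log k(z,z)$. Volumes of divisors are counted with multiplicity.

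We need Gromov's theorem [9, Theorem 1.4.A]: on a bounded symmetric domain of complex dimension $n$, the Hodge Laplacian on square integrable $r$-forms is bounded below by a positive constant whenever $r\ne n$.

THEOREM 4.3. *Let $n\ge3$. Let $Z$ be a random effective divisor in $D$ which is a Poisson factor, and suppose that $\mathbb E[\operatorname{vol}(Z\cap A)^2]<\infty$ for every compact $A\subset D$. Then*

$$\mathbb EZ=\tfrac12\,dd^c\log k(z,z)$$

*for an integral weight $s$. In the ball, the possible values of $\mathbb EZ$ are exactly the forms $\frac L2dd^c\log(1/\delta)$ with $L\in\{0,n+1,2(n+1),\dots\}$.*

PROOF. By Theorem 4.1, it suffices to find a Poisson section with divisor $Z$ whose weight is the one given by $\mathbb EZ$.

*Regularization.* Since $D$ is convex, $Z=dd^cv$ with $v=\log|h|$ and $h\in\mathcal O(D)$. The potential $v$ is determined up to a pluriharmonic function. Fix a bi-$K$-invariant probability density $p\in C_c^\infty(G)$, and put

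$$Pv(g0)=\int p(g')\,v(gg'0)\,dg'.$$

The operator $P$ commutes with $G$ and fixes pluriharmonic functions. Hence

$$w=v-Pv\qquad\text{and}\qquad\alpha=dd^cPv$$

depend only on $Z$, and do so equivariantly.

For $r<r'<1$, the usual local solution of the $dd^c$-equation gives a potential of $Z$ on $rD$ with $L^1$ norm at most $C\operatorname{vol}(Z\cap r'D)$. It follows that $w$ is square integrable with values in $L^1_{\rm loc}$, and that $\alpha$ is square integrable with values in smooth forms.

The function $\mathbb Ew$ is invariant, hence constant. So $\mathbb EZ=\mathbb E\alpha$. This is an invariant real $(1,1)$-form, and therefore equals $\frac12dd^c\log k(z,z)$ for a unique $s\in\mathbb R^m$.

*An equivariant potential.* The form $\beta=\alpha-\mathbb E\alpha$ is a smooth closed $(1,1)$-form with values in $L^2_0$, and $g^*\beta=\sigma(g)\beta$.

For any unitary representation $H$ of $G$, equivariant $H$-valued forms carry the scalar product of their values at $0$. Integration by parts and the Kähler identities hold for them [3, Chapter II]. When $H=L^2(G)$, they are the square integrable forms on $D$ with the usual Laplacian $\Delta$. By Proposition 0.1(i) and Gromov's theorem with $r=2\ne n$, the operator $\Delta$ is invertible on equivariant $L^2_0$-valued $2$-forms.

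Put $\Psi=\Delta^{-1}\beta$. It has type $(1,1)$, and it is smooth by elliptic regularity. From $\Delta d\Psi=d\beta=0$ we get $d^*d\Psi=0$, and then $d\Psi=0$. The Kähler identities now show that $\beta=\Delta\Psi$ is a constant multiple of $dd^c\Lambda\Psi$, where $\Lambda$ is contraction with the Kähler form. Taking real parts, we obtain $\beta=dd^cu$ for a real, smooth, equivariant $L^2_0$-valued function $u$. By Sobolev embedding, $u$ has a version with smooth paths.

*Conclusion.* We have

$$dd^c\Big(v-w-u-\tfrac12\log k(z,z)\Big)=\alpha-\beta-\mathbb E\alpha=0.$$

The function in parentheses is thus $\operatorname{Re}\phi$ for some $\phi\in\mathcal O(D)$. The function $f_\omega=e^{-\phi}h$ has divisor $Z$ and satisfies $|f_\omega|_s=e^{w+u}$. With its phase normalized, it is a Poisson section of weight $s$. Hence $s$ is integral.

In the ball, $L\ge0$ because $Z$ is a positive current. The empty divisor gives $L=0$. Every positive multiple of $n+1$ is attained by the Gaussian zeros of Theorem 4.2. Their local volumes are square integrable, since $\log|f_s(z)|$ has locally bounded second moments. □
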